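\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lem}[Th]{Lemma}
\newtheorem{pro}[Th]{Proposition}
\newtheorem{ex}[Th]{Example}
\newtheorem{rk}[Th]{Remark}
\newcommand{\bpr}{\noindent\emph{Proof: }}
\newcommand{\epr}{\hfill$\Box$\medskip}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\title{On the critical H\"older exponent for pathwise uniqueness of parabolic SPDEs in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far the Lipschitz condition on the diffusion coefficient of a Petrovski\u{\i} parabolic SPDE can be weakened before pathwise uniqueness is lost. For second order operators in any dimension, and a noise with space correlation $|x|^{-\beta}$, we prove that uniqueness fails for the coefficient $|u|^\gamma$ and a small source term whenever $\gamma<\frac12+\frac\beta4$. The uniqueness theorem of Rippl and Sturm is therefore sharp. For the space-time white noise in dimension one, we prove that uniqueness fails below the exponent $\frac34$ even for coefficients bounded away from zero, with no drift and from every bounded continuous initial condition. For the operators $-(-\Delta)^n$, $n\geq2$, we show that no H\"older exponent smaller than one is sufficient, even if the noise is a single Brownian motion.
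\end{abstract}

\section{Introduction - Pathwise uniqueness}
Let $Q$ be a domain of $\bR^d$ and let $A(t,x,D_x)$ be a differential operator of order $2n$ such that $\frac{\partial}{\partial t}-A$ is uniformly parabolic in the sense of Petrovski\u{\i}. Let $F$ be a centered Gaussian noise, white in time, with space correlation $f$. We consider the equation
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=A(t,x,D_x)u+\sigma(t,x,u)\dot F+b(x),\qquad u(0,\cdot)=u_0,
\end{equation}
with homogeneous boundary conditions. Denote by $G$ its Green function and set $G_{t,s}\varphi(x)=\int_QG(t,x;s,y)\varphi(y)dy$. A solution is a continuous random field with bounded second moments, adapted to a filtration $(\cF_t)$ for which $F$ is a martingale measure \cite{W,D}, such that
\begin{equation}\label{evol}
u(t,x)=w(t,x)+\int_0^t\!\!\int_QG(t,x;s,y)\,\sigma(s,y,u(s,y))\,F(ds,dy),
\end{equation}
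where $w(t,\cdot)=G_{t,0}u_0+\int_0^tG_{t,s}b\,ds$. Pathwise uniqueness holds if any two solutions with the same filtration, noise and initial condition coincide.

Except in section 5, we take $n=1$, work on the time interval $[0,1]$, and assume the following.

\medskip\noindent\textbf{(C1)} $Q$ is $\bR^d$ or a smooth bounded convex domain, and $A=\sum_{i,j}\partial_i(a_{ij}(t,x)\partial_j)$, with the conormal Neumann condition on $\partial Q$. The matrix $(a_{ij})$ is symmetric, uniformly positive definite, and bounded together with all its derivatives.

\medskip\noindent\textbf{(C2)} Either $f(x)=|x|^{-\beta}$ with $0<\beta<d\wedge2$, or $d=1$ and $F$ is the space-time white noise. In the second case we set $f=\delta_0$ and $\beta=1$.

\medskip\noindent Under (C1), $G$ is non-negative, satisfies the Chapman-Kolmogorov equation, and has integral one in each space variable. Moreover (see \cite{EI}), for $|k|+2j\leq2$,
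\begin{equation}\label{green}
|D_x^k\partial_t^jG(t,x;s,y)|\leq C(t-s)^{-\frac{d+|k|+2j}2}\exp\Big(-c\frac{|x-y|^2}{t-s}\Big).
\end{equation}

C.~Cardon-Weber and A.~Millet \cite{CWM} proved existence and uniqueness for Petrovski\u{\i} parabolic SPDEs in any dimension. They identified the integrability condition to be imposed on $f$, and assumed that $\sigma$ is Lipschitz in $u$. We ask what remains true when $\sigma$ is only H\"older continuous in $u$, with exponent $\gamma$.

For one-dimensional SDEs the answer is classical. T.~Yamada and S.~Watanabe \cite{YW} proved pathwise uniqueness for $\gamma\geq\frac12$. M.~Barlow \cite{B} showed that it can fail for every $\gamma<\frac12$, even if $\sigma$ is bounded away from zero.

For the heat equation on $\bR^d$, L.~Mytnik, E.~Perkins and A.~Sturm \cite{MPS} proved pathwise uniqueness for $\gamma>\frac{1+\beta}2$, and for $\gamma>\frac12$ when $f$ is bounded. L.~Mytnik and E.~Perkins \cite{MP} obtained it for the white noise when $\gamma>\frac34$. T.~Rippl and A.~Sturm \cite{RS} extended their method to the Riesz kernels in every dimension. In the last two papers a continuous drift, Lipschitz in $u$, is allowed, and the condition is
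\[\gamma>\gamma_c:=\frac12+\frac\beta4 .\]

The known counterexamples concern the white noise in dimension one and the degenerate coefficient $|u|^\gamma$. K.~Burdzy, C.~Mueller and E.~Perkins \cite{BMP} treated non-negative solutions with a source term for $\gamma<\frac12$, and Y.-T.~Chen \cite{C} treated the case $\gamma=\frac12$. C.~Mueller, L.~Mytnik and E.~Perkins \cite{MMP} constructed a non-zero signed solution starting from zero, with no source, for every $\gamma<\frac34$. To our knowledge three questions were left open: whether $\gamma_c$ is sharp for a correlated noise, whether a non-degenerate coefficient restores uniqueness below $\frac34$, and whether there is any result of this type for operators of higher order.

\medskip
This paper answers these questions as follows.
\begin{itemize}
\item In every dimension, for every noise satisfying (C2) and every $\gamma<\gamma_c$, the equation with $\sigma=|u|^\gamma$ and a small source has two distinct non-negative solutions driven by the same noise (Theorem \ref{thdeg}). Hence $\gamma_c$ is the critical exponent for the heat equation.
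\item Barlow's theorem has an analogue for the white noise. For every $\gamma<\frac34$ there is a bounded $\gamma$-H\"older function $\sigma(u)\geq1$ for which pathwise uniqueness fails, with $b=0$ and any bounded continuous $u_0$ (Theorem \ref{thell}).
\item For $A=-(-\Delta)^n$, $n\geq2$, and $f\equiv1$, pathwise uniqueness fails for a coefficient $\sigma(t,x,u)$ which is H\"older continuous of every order $\gamma<1$ (Theorem \ref{thhigh}). The case $n=2$ is the linear part of the Cahn-Hilliard equation.
\end{itemize}
We do not decide the case $\gamma=\gamma_c$, nor uniqueness of non-negative solutions without a source. For $n\geq2$ we do not treat singular correlations.

From \cite{MMP} and \cite{C} we take the idea of feeding two equations with many small masses placed at different points, and of following a mass conditioned to survive. Those papers decompose the solutions into interacting clusters. We instead give each mass its own equation, driven by the same noise. By the comparison principle, the full solution dominates the maximum of these single-source solutions, while its expectation is that of their sum. It is then enough to show that two of them rarely survive together. This is a second moment estimate, and it closes precisely when $\gamma<\gamma_c$.

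\medskip
Section 2 collects facts on linear equations and weak limits. Section 3 studies one source, and then a pair of sources. The results for second order operators are proved in section 4, and higher order operators are treated in section 5. The letters $C$ and $c$ denote positive constants whose value may vary.

\section{Equations driven by a space correlated noise}
Set $\langle\varphi,\psi\rangle_\cH=\int_Q\int_Q\varphi(y)f(y-z)\psi(z)\,dydz$, let $\cH$ be the associated Hilbert space, and put
\[H=1-\frac\beta2 .\]
By (\ref{green}), $G(t,x;s,\cdot)$ is dominated by a Gaussian kernel whose squared $\cH$-norm is at most $C(t-s)^{-\beta/2}$. Burkholder's and Minkowski's inequalities then give, for $k\geq2$ and predictable $\Phi$,
\begin{equation}\label{bdg}
\Big\|\int_{t_0}^t\!\int_QG(t,\cdot;s,y)\Phi(s,y)F(ds,dy)\Big\|^2\leq C_k\int_{t_0}^t(t-s)^{-\frac\beta2}\|\Phi(s)\|^2ds .
\end{equation}
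Here $\|\cdot\|$ may be the norm of $L^k(\Omega\times Q)$, the norm $\sup_x\|\cdot(x)\|_{L^k(\Omega)}$, or the weighted norm $\sup_xe^{|x|}\|\cdot(x)\|_{L^k(\Omega)}$. In particular, Picard's iteration solves (\ref{evol}) uniquely when $\sigma$ is Lipschitz and $w$ is bounded, as in \cite{D,CWM}.

The first lemma is the classical comparison principle (see \cite{DP,S}), in the linear form that we need.

\begin{lem}\label{linear}
Let $\Theta$ be a bounded predictable field. Let $\varphi$ be an $\cF_{t_0}$-measurable random function whose weighted norms are finite for all $k$, and let $v$ solve
\[v(t,x)=G_{t,t_0}\varphi(x)+\int_{t_0}^t\!\int_QG(t,x;s,y)\,(\Theta v)(s,y)\,F(ds,dy).\]
Then the weighted norms of $v(t)$ are bounded in $t$, and:

(i) $E(v(t,x)\,|\,\cF_{t_0})=G_{t,t_0}\varphi(x)$, and $M_t=\int_Qv(t,x)dx$ is a continuous square integrable martingale, with $dM_t=\int_Q\Theta v\,F(dt,dx)$.

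(ii) If $\varphi\geq0$, then $v\geq0$.

(iii) $E\int_Q|v(t,x)|dx\leq E\int_Q|\varphi(x)|dx$.
\end{lem}
\bpr The bounds follow from (\ref{bdg}), and (i) follows from the stochastic Fubini theorem.

For (ii), take an orthonormal basis $(e_j)$ of $\cH$ made of test functions. Let $v^N$ solve the equation in which $F$ is replaced by its projection $\sum_{j\leq N}(f*e_j)(x)\,dB^j_t$, where the $B^j$ are the Brownian motions associated with the $e_j$. The functions $f*e_j$ are bounded, so $v^N$ is a variational solution. It\^o's formula for the negative part, as in \cite{DP}, gives
\[E\|(v^N)^-(t)\|_{L^2}^2\leq C_N\int_{t_0}^tE\|(v^N)^-(s)\|^2_{L^2}ds .\]
Hence $v^N\geq0$. By (\ref{bdg}), dominated convergence and Gronwall's lemma, $v^N(t)\to v(t)$ in $L^2(\Omega\times Q)$.

For (iii), apply (i) and (ii) to $\varphi^+$ and $\varphi^-$. \epr

The difference of two solutions with the same Lipschitz coefficient solves such an equation, $\Theta$ being a difference quotient of $\sigma$.

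The next lemma is the usual construction of weak solutions (see \cite{S,MPS}). It also holds in the setting of section 5, with the same proof.

\begin{lem}\label{limit}
Let $\sigma_j(t,x,u)$ be Borel functions, Lipschitz in $u$, with $|\sigma_j|\leq C(1+|u|)$, which converge uniformly to $\sigma$. For $i=1,2$, let $w_j^i$ be deterministic functions converging uniformly to a bounded continuous function $w$. Let $u^i_j$ solve (\ref{evol}) with data $(w^i_j,\sigma_j)$ and the same noise. Then the moments of $u^i_j(t,x)$ are uniformly bounded. Along a subsequence, $(u_j^1,u_j^2,F)$ converges in law, locally uniformly, to $(u^1,u^2,F)$, where $u^1$ and $u^2$ solve (\ref{evol}) with data $(w,\sigma)$.
\end{lem}
\bpr The moment bounds follow from (\ref{bdg}) and Gronwall's lemma. By (\ref{green}), the increments of the stochastic integrals $u_j^i-w_j^i$ satisfy Kolmogorov's criterion uniformly in $j$, so these fields are tight. Represent $F$ by the Brownian motions $(B^l)$ and use Skorokhod's theorem. The $B^l$ remain Brownian motions for the filtration generated by the limit. Since $\sigma_j(\cdot,u^i_j)\to\sigma(\cdot,u^i)$ pointwise with bounded moments, the stochastic integrals converge. \epr

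For non-degenerate coefficients we use a condition which says that $\sigma$ is nowhere better than $\gamma$-H\"older.

\medskip\noindent\textbf{(W)} There are $C_0,c_0>0$ such that for all $y\in\bR$ and $0<v\leq1$,
\[\int_{y-C_0v}^{y+C_0v}|\sigma(z+v)-\sigma(z)|^2dz\geq c_0v^{1+2\gamma}.\]

\begin{ex}\label{weier}
For $0<\gamma<1$, the Weierstrass function
\[\sigma(z)=1+\sum_{j\geq0}2^{-\gamma j}\big(1+\cos(2^jz)\big)\]
is bounded, $\gamma$-H\"older, at least $1$, and satisfies (W).
\end{ex}
Only (W) needs a proof. Let $\phi$ be a Schwartz function whose Fourier transform is supported in $]\frac12,2[$ and equals $1$ at $1$. Choose $j$ with $1\leq2^jv<2$. Then
\[\Big|\int(\sigma(z+v)-\sigma(z))\,2^j\phi(2^j(z-y))\,dz\Big|=\tfrac12\,2^{-\gamma j}|e^{i2^jv}-1|\geq cv^\gamma .\]
Since $|\sigma(z+v)-\sigma(z)|\leq Cv^\gamma$, the region $|z-y|>C_0v$ contributes at most half of this bound for large $C_0$. Schwarz's inequality gives (W).

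\section{Solutions perturbed by small sources}
In this section and the next we make one of the following assumptions.

\medskip\noindent\textbf{(H.1)} $0<\gamma<\gamma_c$, $\sigma(u)=|u|^\gamma$ and $u_0=0$.

\medskip\noindent\textbf{(H.2)} $d=1$, $F$ is the space-time white noise, $\frac23<\gamma<\frac34$, and $u_0$ is bounded and continuous. The function $\sigma:\bR\to\bR$ is bounded, $\gamma$-H\"older, satisfies (W), and $\inf\sigma>0$.

\medskip\noindent Set
\[\xi=\frac H{1-\gamma},\qquad D=\xi+d .\]
A surviving perturbation of age $r^2$ will have width $r$, height $r^\xi$ and mass $r^D$, up to small powers of $r$. The condition $\gamma<\gamma_c$ is equivalent to $\xi<2$, that is, to
\begin{equation}\label{subcrit}
D<d+2 .
\end{equation}

Fix a continuous function $\chi:Q\to[0,1]$ with compact support in $Q$, not identically zero. Let $0<\eta\leq\frac12$ and $0<T\leq\frac18$. Let $\e>0$ be small, so that in particular $\varrho:=\e^{1/D}\leq\sqrt T$. The constants of this section do not depend on $\e$, $\eta$, $T$ or the position of the sources. We define a Lipschitz coefficient $\sigma_\e$ and a function $w^0$ as follows.
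\begin{itemize}
\item Under (H.1), $\sigma_\e(u)=u^+(u^++\varrho^\xi)^{\gamma-1}$ and $w^0=0$.
\item Under (H.2), $\sigma_\e$ is a mollification of $\sigma$ with $\|\sigma_\e-\sigma\|_\infty\leq\e^3$, and $w^0(t)=G_{t,0}u_0-\eta\int_0^tG_{t,s}\chi\,ds$.
\end{itemize}

Let $\phi$ be a smooth probability density supported in the unit ball. For $z=(t_z,x_z)\in[0,T[\times{\rm supp}\,\chi$, set $\phi_z=\e\varrho^{-d}\phi((\cdot-x_z)/\varrho)$. This function has mass $\e$ and height at most $C\varrho^\xi$. For a finite set $Z$ of such points, let $u^Z$ solve (\ref{evol}) with coefficient $\sigma_\e$ and
\begin{equation}\label{sources}
w(t)=w^0(t)+\sum_{z\in Z}1_{\{t\geq t_z\}}G_{t,t_z}\phi_z .
\end{equation}
All these equations are driven by the same noise. Write $u^0=u^\emptyset$; under (H.1), $u^0=0$. For $t\geq t_z$, set
\[v_z=u^{\{z\}}-u^0,\qquad\Sigma_z=\sigma_\e(u^0+v_z)-\sigma_\e(u^0),\]
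\[M_z(t)=\int_Qv_z(t,x)dx,\qquad\rho_z(t)=(\varrho^2+t-t_z)^{\frac12}.\]
By Lemma \ref{linear}, $v_z\geq0$ and $M_z$ is a martingale starting from $\e$, with $d\langle M_z\rangle=\|\Sigma_z\|_\cH^2dt$. Furthermore,
\begin{equation}\label{first}
|\Sigma_z|\leq Cv_z^\gamma,\qquad Ev_z(t,x)\leq C\e\rho_z(t)^{-d}\exp\Big(-c\frac{|x-x_z|^2}{\rho_z(t)^2}\Big).
\end{equation}

\subsection{The case of one source}
We fix $z$ and drop it from the notation $v_z,\Sigma_z,M_z,\rho_z$. Let $\tau(m)=\inf\{t\geq t_z:M(t)\geq m\}$.

\begin{lem}\label{height}
For $k\geq1$, $\varrho\leq r\leq1$ and $t\geq t_z$,
\begin{equation}\label{h1}
E\Big(\int_Qv(t,x)^kdx\;;\;t<\tau(r^D)\vee(t_z+r^2)\Big)\leq C_k\,\e\,r^{\xi(k-1)} .
\end{equation}
Consequently, for $N\geq0$ and $t\leq2T$,
\begin{equation}\label{h2}
E\int_Qv(t,x)^k\Big(1+\frac{|x-x_z|}{\rho(t)}\Big)^Ndx\leq C_{k,N}\,\e\,\rho(t)^{\xi(k-1)} .
\end{equation}
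\end{lem}
\bpr By interpolation with the case $k=1$, we may assume that $k\geq2$ and $\gamma k>1$. Let $\tau=\tau(r^D)\vee(t_z+r^2)$. The supremum over $t$ of the left hand side of (\ref{h1}) is finite by Lemma \ref{linear}; write it as $\e h^{k-1}$.

Put $t_0=t_z\vee(t-r^2)$. On $\{t<\tau\}$,
\[v(t)=G_{t,t_0}v(t_0)+\int_{t_0}^t\!\int_QG(t,\cdot;s,y)\Sigma(s,y)1_{\{s<\tau\}}F(ds,dy).\]
On this event the first term is at most $Cr^\xi$. Indeed, either $t_0=t_z$ and $\phi_z\leq C\varrho^\xi$, or $t-t_0=r^2$ and $M(t_0)\leq r^D$. The expected integral of the first term is $\e$.

By (\ref{first}) and H\"older's inequality between the exponents $1$ and $k$, we have $E(\int|\Sigma(s)|^kdx;s<\tau)\leq C\e h^{\gamma k-1}$. Hence (\ref{bdg}) yields
\[h^{k-1}\leq Cr^{\xi(k-1)}+Cr^{Hk}h^{\gamma k-1}.\]
Since $H=(1-\gamma)\xi$, this implies $h\leq Cr^\xi$.

To get (\ref{h2}), write $v^k=v^{k-\frac12}v^{\frac12}$ and apply Schwarz's inequality. Then use (\ref{h1}) with exponent $2k-1$ and $r=\rho(t)$, together with (\ref{first}). \epr

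Under (H.2), $\Sigma$ may vanish at points where $v>0$. The next lemma shows that it is of order $v^\gamma$ on average. The proof freezes the coefficient over a short time, as in \cite{FP}.

\begin{lem}\label{average}
Assume (H.2). There are $\kappa_0,c>0$ with the following property. Let $0<\lambda\leq h\leq1$ satisfy $h^{1+\gamma}\leq\kappa_0\lambda$ and $\e^3\leq\kappa_0\lambda^\gamma$. Let $a=h^4$, $t_z\leq s\leq1-a$, $x\in Q$ and $V=G_{s+a,s}v(s)(x)$. Then
\[E\big(\Sigma(s+a,x)^2\,|\,\cF_s\big)\geq cV^{2\gamma}\qquad\mbox{on }\{\lambda\leq V\leq h\}.\]
\end{lem}
\bpr All expectations are conditional on $\cF_s$. Since $\sigma$ is bounded and $2\gamma\geq1$, we have $\Sigma^2\leq Cv$. Using $G^2\leq C(s+a-t)^{-1/2}G$, Lemma \ref{linear} (i) and the Chapman-Kolmogorov equation, we get
\[E|v(s+a,x)-V|^2\leq Ca^{\frac12}V=Ch^2V\leq C\kappa_0V^2 .\]

For $t\in[s,s+a]$, let $Y(t,y)=E(u^0(t,y)|\cF_s)$. Then $E|u^0(t,y)-Y(t,y)|^2\leq Ch^2$. Set $Y_0=Y(s+a,x)$ and
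\[X=\int_s^{s+a}\!\!\int_QG(s+a,x;t,y)\,\sigma_\e(Y(t,y))\,F(dt,dy).\]
The H\"older property of $\sigma_\e$ gives
\[E|u^0(s+a,x)-Y_0-X|^2\leq Ch^{2+2\gamma}\leq C\kappa_0^2V^2 .\]

Given $\cF_s$, the variable $X$ is centered Gaussian, with variance between $ch^2$ and $Ch^2$. The lower bound uses $\inf\sigma>0$ and $\int G(s+a,x;t,y)^2dy\geq c(s+a-t)^{-1/2}$, which follows from $\int G\,dy=1$ and (\ref{green}). So the density of $X$ is at least $c/h$ on $[-C_0h,C_0h]$. This interval contains at least $h/(2V)$ intervals of length $2C_0V$ with disjoint interiors. By (W),
\[E|\sigma(Y_0+X+V)-\sigma(Y_0+X)|^2\geq cV^{2\gamma}.\]
By the two error estimates above and the bound on $\sigma_\e-\sigma$, this increment differs from $\Sigma(s+a,x)$ by at most $C\kappa_0^{\gamma/2}V^\gamma$ in $L^2$. It remains to choose $\kappa_0$ small. \epr

We now weight the probability by the surviving mass: $d\hat P=\e^{-1}M(1)\,dP$. For a non-negative $\cF_t$-measurable variable $X$, one has $\hat EX=\e^{-1}E(M(t)X)$. Under $\hat P$, the process $M$ does not vanish and $1/M$ is a supermartingale. Hence for $m>0$ and $K>1$,
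\begin{equation}\label{trans}
\hat P\big(M(t)\leq m/K\mbox{ for some }t\in[\tau(m),1]\big)\leq1/K .
\end{equation}
Let $\Lambda=\int M^{-2}d\langle M\rangle$. By Girsanov's theorem, $\log M-\frac12\Lambda$ is a local martingale under $\hat P$.

\begin{lem}\label{growth}
For every $\delta>0$ there are $c,C>0$ such that, for $T$ small enough,
\[\hat P\big(M(t)\leq\rho(t)^{D+\delta}\mbox{ for some }t\in[t_z,2T]\big)\leq CT^c .\]
\end{lem}
\bpr We first prove that for $\varrho\leq R\leq\sqrt{2T}$ and $m=R^{D+\delta/2}$,
\begin{equation}\label{hit}
\hat P(\tau(m)>t_z+R^2)\leq CR^c .
\end{equation}
We may assume $m>\e$. Choose $\delta'>0$ so small that $(2H-4\delta')(1+\frac\delta{2D})>2H$. Under (H.2) we have $\gamma\xi>1$, and we also require $4\delta'\leq\gamma\xi-1$. For the integers $i\geq0$ such that $m_i:=2^i\e<m$, set
\[I_i=[\tau(m_i),\tau(2m_i)[\;\cap\;[t_z,t_z+R^2],\qquad r_i=(2m_i)^{\frac1D},\qquad K_i=r_i^{-\delta'}.\]
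Then $\varrho\leq r_i\leq2R^{1+\delta/(2D)}\leq R$. We claim that the length of $I_i$ satisfies
\begin{equation}\label{phase}
\hat E|I_i|\leq C\big(K_i^4R^\beta r_i^{2H}+R^2K_i^{-1}\big).
\end{equation}
On the event in (\ref{hit}), the $I_i$ cover $[t_z,t_z+R^2]$. The bounds (\ref{phase}) form geometric series in $i$, and $\beta+2H=2$. So (\ref{hit}) follows from (\ref{phase}) and the choice of $\delta'$.

To prove (\ref{phase}), we write $r,K$ for $r_i,K_i$. Let $h=Kr^\xi$, and let $B$ be the ball of center $x_z$ and radius $KR$. By (\ref{first}) and by (\ref{h1}) with $k=2$, for $t_z\leq s\leq t_z+2R^2$,
\begin{equation}\label{tails}
E\int_{Q\setminus B}v(s)\,dx+\frac1hE\Big(\int_Qv(s)^2dx\;;\;s<\tau(2m_i)\Big)\leq\frac{C\e}K .
\end{equation}

\emph{Case 1: (H.1) holds.} Call a time $s$ typical if $\int_Bv(s)1_{\{v(s)\leq h\}}dx\geq\frac12M(s)$. At any other time,
\[1\leq\frac2{M(s)}\Big(\int_{Q\setminus B}v(s)\,dx+\frac1h\int_Qv(s)^2dx\Big).\]
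By (\ref{tails}), the non-typical times contribute at most $CR^2/K$ to $\hat E|I_i|$.

We have $\Sigma\geq0$ everywhere, and $\Sigma\geq(2h)^{\gamma-1}v$ where $v\leq h$. Moreover $\|\Sigma\|_\cH^2\geq c(KR)^{-\beta}(\int_B\Sigma\,dx)^2$. This follows from the lower bound of $f$ on $B-B$, or from Schwarz's inequality for the white noise. Hence at a typical time,
\[\frac{d\Lambda}{ds}\geq c(KR)^{-\beta}h^{2\gamma-2}\geq cK^{-4}R^{-\beta}r^{-2H}.\]
Over $I_i$, the process $\log M$ never exceeds its initial value by more than $\log2$. By localization and optional stopping, the $\hat P$-expected increment of $\Lambda$ over $I_i$ is at most $2\log2$. This proves (\ref{phase}).

\emph{Case 2: (H.2) holds.} Now $\beta=2H=1$ and $D=\xi+1$. Set $a=h^4$ and $\lambda=m_i/(RK^2)$. Then $a\leq R^2\wedge2m_i$ and $\e^2\leq\lambda\leq h$. Also
\[h^{1+\gamma}/\lambda\leq2K^4r^{\gamma\xi-1}R\leq2R .\]
So Lemma \ref{average} applies when $T$ is small.

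Let $\tau=\tau(2m_i)\wedge(t_z+R^2)$. We have $E\langle M\rangle_\tau\leq EM(\tau)^2\leq2m_i\e$. Since $\Sigma^2\leq Cv$, we also have $E(\langle M\rangle_{\tau+a}-\langle M\rangle_\tau)\leq Ca\e$. Put $V(s)=G_{s+a,s}v(s)$. Lemma \ref{average} gives
\begin{align*}
E\int_{t_z}^\tau\!\!\int_QV1_{\{\lambda\leq V\leq h\}}\,dxds&\leq C\lambda^{1-2\gamma}E\langle M\rangle_{\tau+a}\leq C\e\,m_i\lambda^{1-2\gamma}\\
&\leq C\e K^2r^{3-2\gamma}R^{2\gamma-1}\leq C\e K^2Rr .
\end{align*}
On the other hand,
\[M(s)=\int_QV(s)\,dx\leq\int_QV1_{\{\lambda\leq V\leq h\}}dx+\int_{Q\setminus B}V\,dx+\frac1h\int_QV^2dx+2KR\lambda .\]
We take expectations on $\{s\in I_i\}$. The second and third terms give at most $C\e/K$ by (\ref{tails}), because $EV(s)=Ev(s+a)$ and $\int V^2\leq\int v(s)^2$. The last term equals $2m_i/K$, and $P(s\in I_i)\leq\e/m_i$ by Doob's inequality. Integrating in $s$ and dividing by $\e$ proves (\ref{phase}).

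\smallskip
Finally, apply (\ref{hit}) and (\ref{trans}) with $R=R_j=2^j\varrho\leq\sqrt{2T}$ and $K=R_j^{-\delta/4}$. Apply also (\ref{trans}) with $m=\e$. Outside an event of $\hat P$-probability at most $C\sum_jR_j^c\leq CT^{c/2}$, we get $M\geq\varrho^{D+3\delta/4}$ on $[t_z,1]$, and $M\geq R_j^{D+3\delta/4}$ on $[t_z+R_j^2,1]$ for all $j$. Every $t\in[t_z,2T]$ is covered by one of these bounds with $\rho(t)\leq3R_j$. This implies the statement for small $T$. \epr

\subsection{The case of two sources}
By (\ref{subcrit}), we can fix $0<\delta<\min(\xi,\beta/6)$ so small that, with $\kappa=\beta/(\beta-6\delta)$,
\begin{equation}\label{alpha}
\alpha:=\kappa(D+\delta)<d+2 .
\end{equation}
Then fix $k\geq2/\delta$ so large that $\theta:=2\gamma/k$ satisfies $(D+\delta)/(1-\theta)\leq D+2\delta$. Define an envelope for $v_z$, and a measure of its violation, by
\[e_z(t,x)=\rho_z(t)^{\xi-\delta}\Big(1+\frac{|x-x_z|}{\rho_z(t)}\Big)^{-\frac{d+2}\gamma},\qquad\Xi_z(t)=\int_{t_z}^t\!\int_Q\Big(\frac{v_z}{e_z}\Big)^kdxds .\]
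Let $S_z$ be the first time at which $M_z\leq\rho_z^{D+\delta}$ or $\Xi_z\geq1$, and let $\mathcal G_z=\{S_z>2T\}$.

\begin{pro}\label{pairs}
For $T$ small enough, the following estimates hold.

(i) $E(M_z(2T);\mathcal G_z)\geq\frac78\e$.

(ii) Let $t_z\leq t_{z'}$ and $r=(t_{z'}-t_z)^{1/2}+|x_z-x_{z'}|$. If $r^\kappa\geq\varrho$, then
\[E\big(M_z(2T)\,;\,\mathcal G_z\cap\mathcal G_{z'}\big)\leq C\e^2\big(r^{-\alpha}+T^{-\frac{D+\delta}2}\big).\]
\end{pro}
\bpr (i) By (\ref{h2}), and since $k\delta\geq2>\xi$,
\[E\,\Xi_z(2T)\leq C\e\int_{t_z}^{2T}\rho_z^{k\delta-\xi}dt\leq C\e T .\]
Schwarz's inequality with the weight $(1+|x-x_z|)^{d+1}$, together with (\ref{h2}), gives $EM_z(2T)^2\leq C\e$. Therefore $E(M_z(2T);\Xi_z(2T)\geq1)\leq C\e\sqrt T$. Combined with Lemma \ref{growth}, this proves (i).

(ii) We write $v,M,\rho,e$ for the objects attached to $z$, and use primes for those attached to $z'$. Note that $\rho\geq\rho'$. Set $t^*=t_{z'}+(r^{2\kappa}\wedge T)$ and $S=t^*\wedge S_z\wedge S_{z'}$. On $\{S_z>t_{z'}\}$, define for $t_{z'}\leq t\leq S$
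\[\Gamma(t)=\int_{t_{z'}}^t\frac{\langle\Sigma_z(s),\Sigma_{z'}(s)\rangle_\cH}{M(s)M'(s)}\,ds .\]
We first show that $|\Gamma(t)|\leq C$.

Fix $s$, and consider the measure $e^\gamma(s,x)f(x-x')e'^\gamma(s,x')\,dxdx'$. Its two marginals have bounded densities. Let $J(s)$ be its total mass. By (\ref{first}) and H\"older's inequality with respect to this measure,
\[|\langle\Sigma_z,\Sigma_{z'}\rangle_\cH|\leq CJ^{1-\theta}\Big(\int_Q(v/e)^kdx\Big)^{\frac\theta2}\Big(\int_Q(v'/e')^kdx\Big)^{\frac\theta2}.\]
We now use H\"older's inequality in time and the definition of $S$. This gives
\begin{equation}\label{gam}
|\Gamma(t)|\leq C\Big(\int_{t_{z'}}^{t^*}(\rho\rho')^{-D-2\delta}J\,ds\Big)^{1-\theta}.
\end{equation}

Let $p_\rho(x)=\rho^{-d}(1+|x|/\rho)^{-d-2}$. Then $p_\rho*p_{\rho'}\leq Cp_\rho$ and $f*p_\rho(x)\leq C(\rho+|x|)^{-\beta}$. Since $\rho(s)+|x_z-x_{z'}|\geq r$, we obtain
\[J\leq C(\rho\rho')^{\gamma(\xi-\delta)+d}\,r^{-\beta}.\]
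As $\gamma\xi+d-D=-H$ and $\rho\geq\rho'$, the integral in (\ref{gam}) is at most
\[Cr^{-\beta}\int_{t_{z'}}^{t^*}\rho'^{\,-2H-6\delta}ds\leq Cr^{-\beta}\rho'(t^*)^{\beta-6\delta}\leq C .\]
The last step uses $\rho'(t^*)\leq2r^\kappa$ and the definition of $\kappa$.

By It\^o's formula, $MM'\exp(-\Gamma)$ stopped at $S$ is a non-negative local martingale. At time $t_{z'}$ it equals $\e M(t_{z'})$. Hence
\[E\big(M(t^*)M'(t^*)\,;\,S_z\wedge S_{z'}>t^*\big)\leq C\e^2 .\]
On this $\cF_{t^*}$-measurable event, $M'(t^*)\geq(r^\kappa\wedge\sqrt T)^{D+\delta}$. The event contains $\mathcal G_z\cap\mathcal G_{z'}$, so the martingale property of $M$ between $t^*$ and $2T$ proves (ii). \epr

\section{Non-uniqueness for second order operators}
We can now state the two main results. Recall that (C1) and (C2) are in force, and that $\chi$ was fixed in section 3.

\begin{Th}\label{thdeg}
Let $d\geq1$ and $0<\gamma<\frac12+\frac\beta4$. For every small enough $T>0$ there is $\eta_0>0$ such that for $0<\eta\leq\eta_0$, the equation
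\[\frac{\partial u}{\partial t}=Au+|u|^\gamma\dot F+\eta\chi,\qquad u(0,\cdot)=0,\]
has two non-negative solutions $u^1,u^2$ on $[0,T]$, with the same filtration and the same noise, such that
\begin{equation}\label{sep}
E\int_Q|u^1(T,x)-u^2(T,x)|\,dx\geq\eta T\int_Q\chi(x)\,dx .
\end{equation}
\end{Th}

\begin{Th}\label{thell}
Assume (H.2). For every small enough $T>0$, the equation
\[\frac{\partial u}{\partial t}=Au+\sigma(u)\dot F,\qquad u(0,\cdot)=u_0,\]
has two solutions $u^1,u^2$ on $[0,T]$, with the same filtration and the same noise, such that $P(u^1(T,\cdot)\neq u^2(T,\cdot))>0$.
\end{Th}

\begin{rk}
Let $Q=\bR^d$ and $A=\frac12\Delta$. Theorem \ref{thdeg} shows that the condition $\gamma>\gamma_c$ of \cite{RS} cannot be lowered, for any $d$ and $\beta$. The drift can be moved into the diffusion coefficient. Indeed, with $w=\eta\int_0^tG_{t,s}\chi\,ds$, the fields $u^i-w$ solve the equation with $b=0$ and $\sigma(t,x,u)=|u+w(t,x)|^\gamma$.

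Theorem \ref{thell} applies to Example \ref{weier}. A bounded $\gamma$-H\"older function is H\"older of every smaller order. So the exponent $\frac34$ of \cite{MP} remains critical in the class of coefficients bounded away from zero.
\end{rk}

\noindent\emph{Proof of Theorems \ref{thdeg} and \ref{thell}:} Fix $T$ as in Proposition \ref{pairs}.

\emph{Step 1: two families of sources.} For small $\ell>0$, consider the points of the lattice $\ell^2\mathbb Z\times\ell\mathbb Z^d$ which lie in $[0,T[\times{\rm supp}\,\chi$. Choose two disjoint subsets $Z_1,Z_2$ of these points such that, as $\ell\to0$,
\[\ell^{d+2}\sum_{z\in Z_i}\delta_z\longrightarrow\tfrac12\chi(x)\,dtdx\quad\mbox{weakly, for }i=1,2 .\]
Such sets exist by the law of large numbers: assign each point independently to $Z_1$, to $Z_2$ or to neither, with probabilities $\chi/2,\chi/2,1-\chi$, and fix a suitable outcome. Set $\e=2\eta\ell^{d+2}$ and $Z=Z_1\cup Z_2$. Then $\e|Z|\to2\eta T\int\chi$.

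Distinct points of $Z$ are at distance $r\geq\ell$, and $\varrho\leq\ell^{(d+2)/D}\leq\ell^\kappa$ by (\ref{alpha}). So Proposition \ref{pairs} (ii) applies to every pair. Since $\alpha<d+2$, the sums $\ell^{d+2}\sum_{z'\neq z}r^{-\alpha}$ are bounded uniformly in $\ell$ and $z$. With $\tilde v_z=v_z(2T)1_{\mathcal G_z}$, we get
\begin{equation}\label{overlap}
\sum_{\{z,z'\}\subset Z}E\int_Q\tilde v_z\wedge\tilde v_{z'}\,dx\leq C_T\,\eta\,\e|Z| ,
\end{equation}
where the sum is over unordered pairs of distinct points. We choose $\eta_0$ such that $C_T\eta_0\leq\frac18$, and fix $\eta\leq\eta_0$.

\emph{Step 2: separation.} Let $V_i=u^{Z_i}-u^0$. Lemma \ref{linear}, applied between consecutive source times, gives
\[V_i\geq0,\qquad V_i(2T)\geq v_z(2T)\ \mbox{ for all }z\in Z_i,\qquad E\int_QV_i(2T)\,dx=\e|Z_i| .\]
Non-negative numbers $y_z$ satisfy $\max_zy_z\geq\sum_zy_z-\sum_{\{z,z'\}}y_z\wedge y_{z'}$. Hence Proposition \ref{pairs} (i) and (\ref{overlap}) yield
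\[E\int_Q(V_1\vee V_2)(2T)\,dx\geq E\int_Q\max_{z\in Z}\tilde v_z\,dx\geq\tfrac34\,\e|Z| .\]
Since $|V_1-V_2|=2(V_1\vee V_2)-V_1-V_2$, we deduce that $E\int|V_1-V_2|(2T)\,dx\geq\frac12\e|Z|$. There is no source after time $T$. So Lemma \ref{linear} (iii) gives
\begin{equation}\label{sepapprox}
E\int_Q|u^{Z_1}(T,x)-u^{Z_2}(T,x)|\,dx\geq\tfrac12\,\e|Z| .
\end{equation}

\emph{Step 3: the limit.} For $Z=Z_i$, the sum in (\ref{sources}) converges to $\eta\int_0^tG_{t,s}\chi\,ds$, uniformly on $[0,T]\times Q$. Indeed, by the Gaussian bound in (\ref{first}), the sources with $t-t_z\leq s_0$ contribute at most $C(\varrho^\xi+\ell^2+s_0)$. The contribution of the other sources converges by Step 1 and (\ref{green}).

We can therefore apply Lemma \ref{limit} to $u^{Z_1}$ and $u^{Z_2}$. Under (H.1), the limits are non-negative and solve the equation of Theorem \ref{thdeg}. Under (H.2), the limiting source cancels the drift contained in $w^0$, so the limits solve the equation of Theorem \ref{thell}.

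The fields $u^{Z_i}$ have uniformly bounded second moments. Moreover $|u^{Z_1}-u^{Z_2}|\leq V_1+V_2$, whose expectation has Gaussian tails in $x$, uniformly in $\ell$. Hence (\ref{sepapprox}) passes to the limit and gives (\ref{sep}) in both cases. \epr

\section{Operators of higher order}
The previous sections rely on the positivity of $G$. When $G$ changes sign, a different mechanism destroys uniqueness for every $\gamma<1$. A first burst of noise creates negative values. A much stronger burst, acting only on negative values, erases them with high probability, so that the mass increases.

Here $Q=[0,\pi]^d$ and $A=-(-\Delta)^n$, with the Neumann conditions $\frac\partial{\partial\nu}\Delta^ju=0$ for $0\leq j<n$. We take $f\equiv1$, so that $F(dt,dx)=dB_t\,dx$ for a real Brownian motion $B$.

\begin{Th}\label{thhigh}
Let $n\geq2$ and $d\geq1$. There are $T,p>0$ and a bounded Borel function $\sigma(t,x,u)$, with $\sigma(t,x,0)=0$ and
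\begin{equation}\label{modulus}
|\sigma(t,x,u)-\sigma(t,x,u')|\leq C|u-u'|\Big(\log\frac1{|u-u'|}\Big)^p\quad\mbox{for }0<|u-u'|\leq\tfrac12,
\end{equation}
such that (\ref{spde}) with $u_0=b=0$ has a non-zero solution on $[0,T]$. Thus pathwise uniqueness and uniqueness in law both fail.
\end{Th}
\bpr All functions will depend on $x$ only through $x_1$, and will be even and $2\pi$-periodic in $x_1$. So we may work in dimension one. We write $\|\cdot\|$ for the root mean square over a period, and $\langle\cdot\rangle$ for the mean.

\emph{Step 1: an ideal cycle.} Let $\mathcal K$ be the kernel of $e^A$ on $\bR$. Since $n\geq2$, we have $\int x^2\mathcal K\,dx=0$, so $\mathcal K$ takes negative values. Let $\psi:\bR\to[0,1]$ be smooth, even and compactly supported, with a unique maximum at $0$. Let $\zeta$ be a standard normal variable. On a circle of large length $N$, set
\[W=e^A\exp(\zeta\psi-\psi^2/2),\qquad Y=\langle W^+\rangle=1+\frac1N\int(W-1+W^-)\,dx .\]
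As $\zeta\to+\infty$, the function $\exp(\zeta\psi-\psi^2/2)-1$ has diverging mass, which concentrates at $0$. So for large $\zeta$, $W$ is negative near a point where $\mathcal K<0$. Hence $E\int W^-dx\geq c>0$ uniformly in large $N$. We also have $E\int(W-1)dx=0$, and $\int|W-1|dx$ has bounded moments. Therefore
\begin{equation}\label{Y}
1+c/N\leq EY\leq1+C/N,\qquad{\rm Var}\,Y\leq C/N^2 .
\end{equation}
For large $k$, let $Y_k$ correspond to $N=N_k=k^{2/3}$. Define $h_k$ by $h_{k+1}=h_k/EY_k$, starting from the value $1$ at some fixed index. Then $h_k\leq C\exp(-ck^{1/3})$.

\emph{Step 2: the coefficient.} Time is divided into cycles $[t_{k+1},t_k]$ with $t_k\downarrow0$. During cycle $k$, the coefficient has period $2\pi/P_k$ in $x$, where $P_k=2^{\lfloor\log_2k\rfloor}$. We describe it in the length unit $\ell_k=2\pi/(P_kN_k)$ and the time unit $\ell_k^{2n}$. In these units the period is $N_k$. For an integer $q$ to be chosen, set
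\[\tau=k^{-2nq},\qquad g=96\log k,\qquad L=k^qh_k,\qquad[u]=(u\wedge L)\vee(-L).\]
The cycle has four phases:
\begin{center}
\begin{tabular}{lll}
phase & duration & coefficient\\ \hline
(a) & $\tau$ & $\tau^{-1/2}\psi(x)[u]$\\
(b) & $1$ & $0$\\
(c) & $\tau$ & $(g/\tau)^{1/2}[u]^-$\\
(d) & $N_k^{2n}(\log k)^2$ & $0$
\end{tabular}
\end{center}
In the original units the cycle lasts $O(k^{-2n}(\log k)^2)$, which is summable. The coefficient is multiplied by $\ell_k^{-n}$. Thus, on cycle $k$,
\[|\sigma(t,x,u)-\sigma(t,x,u')|\leq k^C\big(|u-u'|\wedge2k^qh_k\big).\]
The decay of $h_k$ gives (\ref{modulus}). It also shows that $\sup_{x,u}|\sigma(t,x,u)|\to0$ as $t\to0$.

\emph{Step 3: one cycle.} Suppose that at time $t_{k+1}$ the solution has period $2\pi/P_k$ and mean $m$, with
\begin{equation}\label{state}
\tfrac12h_{k+1}\leq m\leq2h_{k+1},\qquad\|u-m\|\leq(k+1)^{-q}h_{k+1}.
\end{equation}
We claim that, if $q$ is large enough, then for large $k$ and with conditional probability at least $1-Ck^{-2}$, the solution at time $t_k$ has a mean $m'$ such that
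\begin{equation}\label{cycle}
|m'-mY_k|\leq k^{-2}h_k,\qquad\|u-m'\|\leq k^{-q}h_k .
\end{equation}
Here $Y_k$ is built from the normalized Brownian increment of phase (a).

Let $\bar u$ start from $m$ and follow phases (a)--(c), with the truncation removed, and with $A$ removed during (a) and (c). It is explicit: it equals $mW$ after (b), and $m(W^+-\mathcal EW^-)$ after (c). Here $\mathcal E=\exp(-\sqrt g\,\zeta'-g/2)$, with $\zeta'$ standard normal. Throughout, the moments of $\bar u/h_k$ and $\partial_x\bar u/h_k$ up to order four are at most $k^C$, where $C$ does not depend on $q$.

Subtract the equations for $u$ and $\bar u$ in mild form. Use that $e^{tA}$ is a contraction, that $\|(e^{tA}-I)\varphi\|\leq Ct^{1/(2n)}\|\partial_x\varphi\|$, and that $|\bar u-[\bar u]|\leq\bar u^2/L$. It\^o's isometry and Gronwall's lemma, which costs a factor $e^{Cg}$, give at the end of (c)
\[E\|u-\bar u\|^2\leq k^C\big(k^{-2q}+\tau^{\frac1n}+(h_k/L)^2\big)h_k^2=3k^{C-2q}h_k^2 ,\]
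with $C$ independent of $q$. We fix $q$ so that this is at most $k^{-8}h_k^2$. Outside an event of probability $Ck^{-2}$, we then have
\[\|u-\bar u\|\leq k^{-3}h_k,\qquad\|W\|\leq k,\qquad\mathcal E\leq e^{-g/4}=k^{-24}.\]
Phase (d) preserves the mean, and multiplies the norm of the mean-zero part by at most $\exp(-c(\log k)^2)$. This proves (\ref{cycle}).

\emph{Step 4: conclusion.} Fix a large $k_0$ and set $T=t_{k_0}$. For $j>k_0$, let $u_j$ be the solution which starts from the constant $h_j$ at time $t_j$, extended by $h_j$ to earlier times. The variables $Y_k$ are independent, and $\sum_{k\geq k_0}N_k^{-2}\leq Ck_0^{-1/3}$. By (\ref{Y}) and Doob's inequality, with probability at least $1-Ck_0^{-1/3}$, all the products
\[\Pi_k=\prod_{i=k}^{j-1}\frac{Y_i}{EY_i},\qquad k_0\leq k\leq j,\]
belong to $[\frac34,\frac54]$. On this event, as long as (\ref{cycle}) has held,
\[\Big|\frac{\langle u_j(t_k)\rangle}{h_k}-\Pi_k\Big|\leq2\sum_{i\geq k_0}i^{-2}\leq\frac14 ,\]
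so (\ref{state}) holds at the start of the next cycle. Hence, for $k_0$ large and all $j>k_0$,
\[P\big(\langle u_j(T)\rangle\geq h_{k_0}/2\big)\geq\tfrac12 .\]
Apply Lemma \ref{limit} with $w_j=h_j\to0$ and $\sigma_j=\sigma1_{\{t\geq t_j\}}$. The limit solves the equation with zero initial condition and satisfies the same inequality. Since $0$ is also a solution, the proof is complete. \epr

\end{document}
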